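\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand\bE{{\mathbb E}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bT{{\mathbb T}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cA{{\mathcal A}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cN{{\mathcal N}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tp}{top}

\begin{document}

\title{Shrinking targets and Stein's method on Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the map $x\mapsto ax\pmod 1$ when the initial point has independent, identically distributed digits in a base multiplicatively independent of~$a$. We prove that every sequence of arcs has the strong Borel--Cantelli property. For the doubling map on the middle-third Cantor set this settles Velani's conjecture on dyadic approximation, with no monotonicity assumption. We also obtain a central limit theorem with a polynomial rate, and a law of the iterated logarithm, for observables of bounded variation. The proofs condition on the past across a time gap. The required decay of correlations is derived from linear forms in logarithms.
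\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $a,b\ge2$ be multiplicatively independent integers, and let $Tx=ax$ act on the circle $\bT=\bR/\bZ$. Let $\omega_1,\omega_2,\dots$ be independent digits with a common law on $\{0,\dots,b-1\}$ which is not a point mass, and let $\mu$ be the distribution of
\[
x=\sum_{i\ge1}\omega_i b^{-i}.
\]
The basic example has $a=2$ and $b=3$, with the digits $0$ and $2$ equally likely. Then $T$ is the doubling map and $\mu$ is the natural measure on the middle-third Cantor set. This measure is singular, it is not $T$-invariant, and its Fourier transform does not tend to zero. We ask whether the sequence $T^nx$ nevertheless obeys the limit laws known for Lebesgue measure, namely the Borel--Cantelli lemma of Philipp~\cite{Philipp} and the central limit theorem of Kac~\cite{Kac}.

The law of large numbers is classical. Cassels~\cite{Cassels} and Schmidt~\cite{Schmidt} proved that almost every point of the Cantor set is normal in base~$2$; see \cite{FS,Host,HS} for generalizations. The Borel--Cantelli problem is the subject of a conjecture of Velani, recorded in~\cite{ACY}: for a monotone sequence $\psi_n\ge0$, the Cantor measure of
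\[
\mathcal W(\psi)=\{x:\|2^nx\|<\psi_n\text{ for infinitely many }n\}
\]
should be zero or one according as $\sum\psi_n$ converges or diverges. Approximation by triadic rationals was settled in~\cite{LSV}, and approximation by all rationals in~\cite{BHZ}. In the dyadic problem the first results are due to Allen, Chow and Yu~\cite{ACY}. For $\psi_n=n^{-\tau}$, where the conjectured threshold is $\tau=1$, measure zero was proved for $\tau$ above approximately $1.55$ in~\cite{ABCY}, and full measure for $\tau\le0.01$ in~\cite{Baker}. The preprints~\cite{DLWW,Bandi} enlarge these ranges by means of averaged Fourier estimates. To our knowledge, earlier work leaves the conjecture open on both sides of $\tau=1$, and gives no central limit theorem for the binary digits of a point of the Cantor set.

We solve both problems, for all $a$, $b$ and $\mu$ as above. Our starting point is the adaptation of Stein's method~\cite{Stein} to dynamical systems by Hella, Lepp\"anen and Stenlund~\cite{HLS}. They separate each observation from the others by a time gap, and estimate the remaining correlation by conditioning on sets where the past is almost constant. Here those sets are the base-$b$ cylinders. The conditional measures are rescaled copies of $\mu$, so loss of memory across the gap becomes a statement about the Fourier transform of~$\mu$. One modification is needed. Since $T^nx$ depends on all the early digits of $x$, we only obtain decorrelation from the past. We therefore apply Stein's equation to one block of time after another, as R\"ollin~\cite{Rollin} does for martingales.

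The new ingredients are two Fourier estimates, Theorems~\ref{thm:freq} and~\ref{thm:time}. Stewart~\cite{Stewart} used linear forms in logarithms to find at least a constant times $\log n/\log\log n$ nonzero ternary digits in $2^n$, and~\cite{ACY} applied his argument to individual coefficients $\hat\mu(h2^n)$. Such a bound is too weak to be summed over $h$ or over~$n$. To sum over $h$, we find many blocks of digits, each of which distinguishes all the frequencies from one another. (Bounding a product block by block with the help of well-separated points is familiar from the study of missing digits, e.g.,~\cite{Maynard}.) To sum over $n$, we run Stewart's argument on two scales, one inside the other.

\smallskip
\noindent{\bf Notations and conventions.} We write $\|y\|$ for the distance from $y$ to $\bZ$, $e(y)=e^{2\pi iy}$, and $\hat\mu(t)=\bE\,e(tx)$ for real~$t$. Arcs may or may not contain their endpoints. The Lebesgue measure of $G\subset\bT$ is $|G|$, and $\int f$ is the Lebesgue integral over~$\bT$. We set
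\[
\cF_m=\sigma(\omega_1,\dots,\omega_m),\qquad x_m=\sum_{i\le m}\omega_ib^{-i},\qquad m_n=\Bigl\lfloor \frac{n\log a}{\log b}\Bigr\rfloor,
\]
so that $0\le x-x_m\le b^{-m}$ and $1\le a^nb^{-m_n}<b$. The letter $C$ denotes a constant which may change from line to line. It may depend on $a$, $b$, $\mu$, and on $f$ and $\ve$ when these are present.

\smallskip
\noindent{\bf Structure of the paper.} The main results are in Section~\ref{sec:results}, and Section~\ref{sec:review} collects the tools taken from the literature. Section~\ref{sec:prelim} states the two Fourier estimates and converts them into probabilistic form. The main results are deduced in Section~\ref{sec:proofs}. The Fourier estimates are verified in Section~\ref{sec:verify}, which does not use the probabilistic arguments.

\section{Main results}\label{sec:results}

\subsection{Shrinking targets}

\begin{thm}\label{thm:BC}
Let $I_1,I_2,\dots$ be arbitrary arcs in $\bT$, and let $\Psi(N)=\sum_{n=1}^N|I_n|$.
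\begin{itemize}
\item[(i)] If $\Psi$ is bounded, then for $\mu$-almost every $x$ there are only finitely many $n$ with $T^nx\in I_n$.
\item[(ii)] If $\Psi$ is unbounded, then for $\mu$-almost every $x$,
\[
\lim_{N\to\infty}\frac{\#\{1\le n\le N:T^nx\in I_n\}}{\Psi(N)}=1.
\]
\end{itemize}
\end{thm}

The arcs need not be nested or have a common center, and their lengths need not be monotone. Arcs centered at the origin give the following.

\begin{cor}[Velani's conjecture]
Let $\mu$ be the middle-third Cantor measure and $\psi_n\ge0$ any sequence. Then $\mu(\mathcal W(\psi))=0$ if $\sum\psi_n<\infty$, and $\mu(\mathcal W(\psi))=1$ otherwise.
\end{cor}

Multiplicative independence cannot be dropped: for $a=b=3$, orbits in the Cantor set never enter the arc $(\frac13,\frac23)$.

\subsection{Normal approximation}
Let $f:\bT\to\bR$ have bounded variation and $\int f=0$. Then $|\hat f(h)|\le C/|h|$, and Parseval's identity gives
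\begin{equation}\label{eq:rho}
\rho_j=\int f\cdot f\circ T^j=O(a^{-j}).
\end{equation}
Set $\sigma^2=\rho_0+2\sum_{j\ge1}\rho_j$. The Wasserstein distance $d_W$ of two laws is the supremum of the difference between their integrals over all $1$-Lipschitz functions.

\begin{thm}\label{thm:CLT}
Let $f$ be as above with $\sigma>0$, and let $x$ have distribution~$\mu$. For every $\ve>0$ and $N\ge1$,
\begin{equation}\label{eq:CLT}
d_W\Bigl(\frac1{\sqrt N}\sum_{n=0}^{N-1}f(T^nx),\ \cN(0,\sigma^2)\Bigr)\le CN^{-1/5+\ve}.
\end{equation}
Moreover, almost surely,
\begin{equation}\label{eq:LIL}
\limsup_{N\to\infty}\frac{1}{\sqrt{2N\log\log N}}\sum_{n=0}^{N-1}f(T^nx)=\sigma.
\end{equation}
\end{thm}

The centering and the variance are those of Lebesgue measure, however small the dimension of $\mu$ may be. We do not expect the exponent $1/5$ to be optimal. The choice $f=1_{[1/2,1)}-\frac12$ refines the theorem of Cassels and Schmidt:

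\begin{cor}
Let $x$ be distributed according to the middle-third Cantor measure, and let $Z_N$ be the number of ones among its first $N$ binary digits. Then $(2Z_N-N)/\sqrt N$ converges in distribution to $\cN(0,1)$, and $\limsup\,(2Z_N-N)/\sqrt{2N\log\log N}=1$ almost surely.
\end{cor}

\section{Review of the tools}\label{sec:review}

\subsection{Stein's method and martingales}
If $s>0$, $Z\sim\cN(0,s^2)$ and $\varphi$ is $1$-Lipschitz, then Stein's equation
\begin{equation}\label{eq:Stein}
s^2A'(y)-yA(y)=\varphi(y)-\bE\varphi(Z)
\end{equation}
has a solution $A$, with $A'$ absolutely continuous, such that
\[
\|A\|_\infty\le2,\qquad\|A'\|_\infty\le s^{-1},\qquad\|A''\|_\infty\le2s^{-2};
\]
see \cite[Lemma 2.4]{CGS} and \cite[Section 3]{HLS}. The next lemma is a variant of the argument in~\cite{Rollin}.

\begin{lem}\label{lem:Stein}
Let $Y_1,\dots,Y_q$ be martingale differences with respect to finite sigma-algebras $\cH_0\subset\dots\subset\cH_q$. Suppose that $0<v\le\beta^2$ and, for all $r$,
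\[
|\bE[Y_r^2|\cH_{r-1}]-v|\le\delta,\qquad\bE|Y_r|^3\le\beta^3.
\]
Then $d_W(Y_1+\dots+Y_q,\cN(0,qv))\le2\delta\sqrt{q/v}+3\beta^3v^{-1}(1+\log q)$.
\end{lem}

\begin{proof}
Let $U_r=Y_1+\dots+Y_r$, and let $Z_k\sim\cN(0,kv)$ be independent of $\cH_q$. For a $1$-Lipschitz $\varphi$, the difference $\bE\varphi(U_q)-\bE\varphi(Z_q)$ is the sum over $1\le r\le q$ of
\[
\bE\varphi(U_{r-1}+Y_r+Z_{k-1})-\bE\varphi(U_{r-1}+Z_k),\qquad k=q-r+1.
\]
Condition on an atom of $\cH_{r-1}$, and solve \eqref{eq:Stein} with $s^2=kv$ and the test function $\varphi(U_{r-1}+\cdot)$. Write $Y=Y_r$ and $Z=Z_{k-1}$. Gaussian integration by parts gives $\bE[ZA(Y+Z)]=(k-1)v\,\bE A'(Y+Z)$. Hence the conditional difference equals
\[
\bE[vA'(Y+Z)-YA(Y+Z)].
\]
Expand around $Z$. The term $YA(Z)$ has mean zero, so the absolute value is at most $\delta\|A'\|_\infty+\|A''\|_\infty\bE[v|Y|+\frac12|Y|^3]$. After averaging over the atoms, this is at most $\delta(kv)^{-1/2}+3\beta^3(kv)^{-1}$. Sum over $k$.
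\end{proof}

We also need a special case of Stout's theorem~\cite{Stout}.

\begin{lem}\label{lem:Stout}
Let $(Y_i,\cH_i)$ be martingale differences with $|Y_i|\le c_i$ for constants $c_i$, and let $s_i^2=\sum_{r\le i}\bE[Y_r^2|\cH_{r-1}]$. If $s_i\to\infty$ and $c_is_i^{-1}(\log\log s_i^2)^{1/2}\to0$ almost surely, then $\limsup\,(Y_1+\dots+Y_i)/(2s_i^2\log\log s_i^2)^{1/2}=1$ almost surely.
\end{lem}

\subsection{The Erd\H os--Tur\'an inequality}
For an arc $I$ and an integer $H\ge1$, Selberg's trigonometric polynomials $S^\pm$ have degree at most $H$ and satisfy $S^-\le1_I\le S^+$ and $\int|S^\pm-1_I|=1/(H+1)$; see \cite[Chapter 1]{Montgomery}. Their Fourier coefficients are thus at most $|I|+1/(H+1)$ in absolute value. Consequently, for a probability measure $\nu$ on $\bT$,
\begin{equation}\label{eq:ET}
\sum_{0<|h|\le H}|\hat\nu(h)|\le\delta\le1\quad\Longrightarrow\quad\bigl|\nu(I)-|I|\bigr|\le\delta|I|+2/H.
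\end{equation}

\subsection{Linear forms in logarithms}
We use the following case of the theorems of Baker--W\"ustholz~\cite{BW} and Matveev~\cite{Matveev}. Let $\alpha_1,\alpha_2,\alpha_3$ be positive rationals, the numerator and denominator of $\alpha_i$ being at most $e^{A_i}$ with $A_i\ge1$. Let $u_i$ be integers with $|u_i|\le U$, where $U\ge2$. If $\prod\alpha_i^{u_i}\ne1$, then
\begin{equation}\label{eq:BW}
\Bigl|\prod\alpha_i^{u_i}-1\Bigr|\ge\exp(-C_*A_1A_2A_3\log U),
\end{equation}
with an absolute constant $C_*$.

\begin{lem}\label{lem:Baker}
There is $C_0=C_0(a,b)\ge2$ with the following property. If $J\ge2$, $v$, $r$, $s$ are integers, $1\le P\le J/C_0$ and $1\le r,s\le b^P$, then
\[
|a^Jb^vr/s-1|\ge b^{-C_0P\log J}.
\]
\end{lem}

\begin{proof}
We may assume that the left side is below $\frac12$, so that $|v|\le CJ$. By multiplicative independence, there are two primes at which the valuations of $a$ and $b$ form an invertible $2\times2$ matrix. Thus $a^Jb^v=s/r$ would imply $J\le CP$, which is excluded for large $C_0$. Now apply \eqref{eq:BW} to $a$, $b$ and $r/s$.
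\end{proof}

\section{Preliminary results}\label{sec:prelim}

\subsection{Statements}
Since $b^m(x-x_m)$ is a copy of $x$ independent of $\cF_m$, we have
\begin{equation}\label{eq:cond}
\bE[e(hT^nx)|\cF_m]=e(ha^nx_m)\,\hat\mu(ha^nb^{-m}),\qquad h\in\bZ.
\end{equation}
The difference $m_n-m$ is the time gap, measured in base-$b$ digits. Our first estimate concerns a single time and many frequencies. Put
\[
K_n=\bigl\lceil\exp\sqrt{\log n}\,\bigr\rceil.
\]

\begin{thm}\label{thm:freq}
There is $c>0$ such that the following holds for all sufficiently large $n$. Let $K$, $m$ and $H\ge1$ be integers with $K_n\le K\le\sqrt n$, $0\le m\le m_n-K$ and $\log H\le K^{c/\log\log n}$. Then
\[
\sum_{0<|h|\le H}|\hat\mu(ha^nb^{-m})|\le K^{-c/\log\log n}.
\]
\end{thm}

The second concerns a single frequency and many times.

\begin{thm}\label{thm:time}
For every $\ve>0$ there is $C$ such that, for all $N\ge1$ and all real $t$ with $|t|\ge1$,
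\[
\sum_{j=0}^N|\hat\mu(ta^j)|\le CN^\ve.
\]
\end{thm}

Both theorems are proved in Section~\ref{sec:verify}.

\subsection{Equidistribution across the gap}
Write $\delta_n=(\log n)^{-3}$.

\begin{lem}\label{lem:equi}
The following hold for all sufficiently large $n$.
\begin{itemize}
\item[(a)] If $0\le m\le m_n-K_n$ and $I$ is an arc, then
\[
\bigl|\bP(T^nx\in I|\cF_m)-|I|\bigr|\le\delta_n|I|+2n^{-3}.
\]
\item[(b)] If $G$ is a union of at most $\exp(K_n^2)$ disjoint arcs, then
\[
\bP(T^nx\in G)\le(1+\delta_n)|G|+2n^{-3}.
\]
\end{itemize}
\end{lem}

\begin{proof}
Combine \eqref{eq:cond}, Theorem~\ref{thm:freq} and \eqref{eq:ET}. For (a), take $K=K_n$ and $H=n^3$, and note that $K_n^{c/\log\log n}$ eventually exceeds every fixed power of $\log n$. For (b), take $m=0$, $K=\lfloor\sqrt n\rfloor$ and $H=\lceil n^3\exp(K_n^2)\rceil$, and add the bounds for the individual arcs. This $H$ is admissible because $\log H\le\exp(3\sqrt{\log n})$ for large~$n$.
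\end{proof}

\subsection{Martingale approximation}
Let $f$ be as in Theorem~\ref{thm:CLT}, and let $\cG_k=\cF_{m_k}$. The atoms of $\cG_k$ are approximate level sets of the sum of the first $k$ observations. Conditioning on them produces a martingale, in the manner of Gordin~\cite{Gordin}.

\begin{lem}\label{lem:mart}
Let $\ve>0$, $N\ge2$ and $B=N^\ve$. There is a function $g=g_N$ with $\|g\|_\infty\le\|f\|_\infty$ such that
\[
S_k=\sum_{n=0}^{k-1}g(T^nx)\qquad\text{and}\qquad M_k=\bE[S_N|\cG_k]
\]
have the following properties:
\begin{itemize}
\item[(a)] $\bE|f(T^nx)-g(T^nx)|\le C(N^{-2}\log N+(n+1)^{-3})$ for $n\ge0$;
\item[(b)] $|M_k-S_k|\le CB$ for $0\le k\le N$, and hence $|M_k-M_{k-1}|\le CB$ for $k\ge1$;
\item[(c)] $\bigl|\bE[(M_{k+L}-M_k)^2|\cG_k]-\sigma^2L\bigr|\le CB^2L^{2/3}$ for $0\le k<k+L\le N$.
\end{itemize}
\end{lem}

\begin{proof}
Let $g=f*F$, where $F$ is the Fej\'er kernel of order $N^2$. For a trigonometric polynomial $u$, put $\|u\|_*=\sum_h|\hat u(h)|$. Then $\int g=0$, $|\hat g|\le|\hat f|$, $\|g\|_*\le C\log N$ and $\|g'\|_\infty\le CN^2$.

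(a) Suppose that a probability measure $\nu$ satisfies $\nu(I)\le2|I|+\delta$ for all arcs. We can bound $|f(y)-f(y-s)|$ by the mass of $[y-|s|,y+|s|]$ under the Stieltjes measure of the variation function of $f$. Fubini's theorem then gives $\int|f(y)-f(y-s)|\,d\nu(y)\le C(|s|+\delta)$. Integrating against $F(s)\,ds$,
\begin{equation}\label{eq:fg}
\int|f-g|\,d\nu\le C(N^{-2}\log N+\delta).
\end{equation}
By Lemma~\ref{lem:equi}(a), the law of $T^nx$ qualifies with $\delta=C(n+1)^{-3}$.

(b) Apply \eqref{eq:cond} and Theorem~\ref{thm:time} with $t=ha^kb^{-m_k}$ for each $h\ne0$. For every trigonometric polynomial $u$ we obtain
\begin{equation}\label{eq:gap}
\sum_{n=k}^N\Bigl\|\bE[u(T^nx)|\cG_k]-\int u\Bigr\|_\infty\le CN^{\ve/2}\|u\|_*.
\end{equation}
With $u=g$, this gives $|\bE[S_N-S_k|\cG_k]|\le CB$. On an atom of $\cG_k$, the point $x$ ranges over an interval of length at most $ba^{-k}$. So $g(T^nx)$ oscillates there by at most $C\min(1,N^2a^{n-k})$, and $S_k$ by at most $C\log N$. This proves (b).

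(c) The Lebesgue correlations of $g$ are $O(a^{-j})$, as in \eqref{eq:rho}. By \eqref{eq:fg} for Lebesgue measure, they differ from $\rho_j$ by $O(N^{-2}\log N)$. Therefore
\begin{equation}\label{eq:Leb}
\int\Bigl(\sum_{n=l}^{l'-1}g\circ T^n\Bigr)^2=\sigma^2(l'-l)+O(1),\qquad0\le l<l'\le N.
\end{equation}
Split $[k,k+L)$ into at most $2L^{1/3}$ intervals $[l,l')$ of length at most $K=\lceil L^{2/3}\rceil$. By orthogonality,
\[
\bE[(M_{k+L}-M_k)^2|\cG_k]=\sum_{[l,l')}\bE[(M_{l'}-M_l)^2|\cG_k].
\]
By (b), each term on the right is at most $CB^2K$, and $M_{l'}-M_l$ is within $CB$ of $S_{l'}-S_l$. Replacing the former by the latter changes each term by at most $CB^2\sqrt K$, and the sum by at most $CB^2L^{2/3}$.

Finally, expand $\sum_{[l,l')}(S_{l'}-S_l)^2$ and group the products by their lag $j$, where $0\le j<K$. Each group is once or twice a sum of $u_j(T^nx)$ over a subset of $[k,N]$, where $u_j=g\cdot g\circ T^j$ and $\|u_j\|_*\le C\log^2N$. By \eqref{eq:gap}, the conditional expectation of the whole expression is within $CKB$ of its Lebesgue integral. By \eqref{eq:Leb}, that integral is $\sigma^2L+O(L^{1/3})$.
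\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:BC}}
Finitely many arcs do not affect the conclusions. We may thus assume that $I_n$ is empty for $n<n_0$, where $n_0$ is a large constant, and consider only $n\ge n_0$. Put
\[
E_n=\{T^nx\in I_n\},\qquad\ell_n=|I_n|,\qquad\lambda_n=(1+\delta_n)\ell_n+10n^{-3}.
\]
Lemma~\ref{lem:equi}(a) gives $\bP(E_n)\le\lambda_n$, which proves (i). For (ii), we estimate $\bP(E_n\cap E_{n'})$ for $n'=n+j>n$.

\emph{Case $1^\circ$: $j>K_n^{3/2}$.} Let $m=m_n+K_n$. Then $m\le m_{n'}-K_{n'}$. Indeed, $m_{n'}-m_n\ge j\log_ba-1$; if $n'\le2n$ then $K_{n'}\le2K_n$, and otherwise $j\ge n'/2$. Moreover, $a^n(x-x_m)\le b^{1-K_n}\le n^{-3}$.

Let $E_n^+\in\cF_m$ be the event that $a^nx_m$ lies within $n^{-3}$ of $I_n$ modulo one. It contains $E_n$, and it forces $T^nx$ into an arc of length at most $\ell_n+4n^{-3}$. Hence $\bP(E_n^+)\le\lambda_n$. Conditioning on $\cF_m$ and using Lemma~\ref{lem:equi}(a) at time $n'$, we get
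\[
\bP(E_n\cap E_{n'})\le\lambda_n\lambda_{n'}.
\]

\emph{Case $2^\circ$: $j\le K_n^{3/2}$.} The set $G=I_n\cap T^{-j}I_{n'}$ consists of at most $2a^j\le\exp(K_n^2)$ arcs. Covering $I_n$ by at most $a^j\ell_n+1$ arcs of length $a^{-j}$ shows that $|G|\le(\ell_n+a^{-j})\ell_{n'}$. By Lemma~\ref{lem:equi}(b),
\[
\bP(E_n\cap E_{n'})\le\lambda_n\lambda_{n'}+2a^{-j}\ell_{n'}+2n^{-3}.
\]

Let $R(N)=\sum_{n\le N}1_{E_n}$ and $\Psi=\Psi(N)$. Since $\sum K_n^{3/2}n^{-3}<\infty$, the two cases yield
\[
\bE R(N)^2\le\Bigl(\sum_{n\le N}\lambda_n\Bigr)^2+C\Psi+C.
\]
Splitting the sum at $n=\sqrt\Psi$ shows that $\sum_{n\le N}\delta_n\ell_n\le C\Psi(\log\Psi)^{-3}$ for large $N$. So both $\sum_{n\le N}\lambda_n$ and, by Lemma~\ref{lem:equi}(a), $\bE R(N)$ equal $\Psi+O(\Psi(\log\Psi)^{-3})$. It follows that
\[
\bE\bigl(R(N)/\Psi(N)-1\bigr)^2\le C(\log\Psi(N))^{-3}.
\]
Let $N_k$ be the least integer with $\Psi(N_k)\ge e^{\sqrt k}$. The last bound is summable along $N_k$, so $R(N_k)/\Psi(N_k)\to1$ almost surely. As $R$ and $\Psi$ are nondecreasing and $\Psi(N_{k+1})/\Psi(N_k)\to1$, part (ii) follows.\qed

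\subsection{Proof of Theorem~\ref{thm:CLT}}
Use Lemma~\ref{lem:mart} with $L=\lfloor N^{3/5}\rfloor$ and $q=\lfloor N/L\rfloor$, and put $Y_r=M_{rL}-M_{(r-1)L}$. By part (b) and Burkholder's inequality, $\bE|Y_r|^3\le(CB\sqrt L)^3$. By part (c), Lemma~\ref{lem:Stein} applies with $v=\sigma^2L$ and $\delta=CB^2L^{2/3}$, and gives
\[
d_W\bigl(M_{qL}-M_0,\cN(0,\sigma^2qL)\bigr)\le CB^2N^{1/2}L^{-1/3}+CB^3\sqrt L\log N.
\]
Parts (a) and (b), with orthogonality of the increments after time $qL$, show that
\[
\bE\Bigl|\sum_{n<N}f(T^nx)-(M_{qL}-M_0)\Bigr|\le CB\sqrt L.
\]
Also, $d_W(\cN(0,\sigma^2qL),\cN(0,\sigma^2N))\le\sigma\sqrt L$. The total is at most $CN^{3/10+4\ve}$. Dividing by $\sqrt N$ and renaming $\ve$ proves \eqref{eq:CLT}.

For \eqref{eq:LIL}, divide each range $[16^{k-1},16^k)$, $k\ge1$, into blocks of length $L=2^{k-1}$. Let $1=t_0<t_1<\cdots$ be the endpoints of all the blocks. For a block $[t_{i-1},t_i)$ in the $k$th range, put $Y_i=M_{t_i}-M_{t_{i-1}}$, where $M$ is the martingale of Lemma~\ref{lem:mart} with $N=16^k$ and $\ve=1/100$. Then $(Y_i,\cG_{t_i})$ is a sequence of martingale differences, and $|Y_i|\le Ct_i^{1/4}$ by part (b). Since $B^2L^{-1/3}\to0$, part (c) gives $s_i^2\sim\sigma^2t_i$. Thus Lemma~\ref{lem:Stout} applies.

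For $t_i\le t<t_{i+1}$, part (b) shows that
\[
\Bigl|\sum_{n<t}f(T^nx)-\sum_{r\le i}Y_r\Bigr|\le Ct^{1/4}+\sum_{k\ge1}\ \sum_{16^{k-1}\le n<16^k}|f-g_{16^k}|(T^nx).
\]
The double series has finite expectation by part (a). As $t_{i+1}/t_i\to1$, we obtain \eqref{eq:LIL}.\qed

\section{Verifying the Fourier estimates}\label{sec:verify}

\subsection{Active indices}
Put $\eta=1/(2b)$. Call $i\in\bZ$ \emph{active} for a real number $t$ if $\|tb^{-i}\|\ge\eta$. Let $\cA(t)$ be the set of active indices, and let $\alpha(t)$ be the number of positive ones.

We have $\hat\mu(t)=\prod_{i\ge1}\phi(tb^{-i})$, where $\phi(y)=\bE\,e(\omega_1y)$. Fix two digits with probabilities $\pi_1,\pi_2>0$, and let $D\in[1,b)$ be their difference. Since $|\phi(y)|^2\le1-2\pi_1\pi_2(1-\cos2\pi Dy)$, there is $\kappa\in(0,1)$ such that
\begin{equation}\label{eq:kappa}
|\hat\mu(t)|\le\kappa^{\alpha(Dt)},\qquad t\in\bR.
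\end{equation}

If $\|y\|<\eta$, then $\|by\|=b\|y\|$. By iteration,
\begin{equation}\label{eq:run}
i-L+1,\dots,i\notin\cA(t)\quad\Longrightarrow\quad\|tb^{-(i-L)}\|=b^L\|tb^{-i}\|.
\end{equation}
For $t\ne0$, the largest active index $\tp(t)$ is the integer determined by
\[
\eta\le|t|\,b^{-\tp(t)}<\tfrac12.
\]
We call $\tp(t)-i$ the \emph{depth} of the index $i$ for $t$.

\subsection{Proof of Theorem~\ref{thm:freq}}
Let $c=|\log\kappa|/9$ and $\Theta=K^{c/\log\log n}$. Since $K\ge K_n$, we have $\Theta\to\infty$ uniformly as $n\to\infty$. Put
\[
\theta=Da^nb^{-m_n}\in[1,b^2),\qquad\delta=\frac1{2(b+1)H},\qquad j=\lceil\log_b(1/\delta)\rceil\ge2.
\]
For large $n$ we have $j\le C\Theta\le\sqrt K$. For $y\in\bR$, let $\alpha_j(y)$ be the number of $0\le l<j$ with $\|b^ly\|\ge\eta$. If $[l_s,l_s+j)$, $0\le s<w$, are disjoint subintervals of $[0,K)$, then \eqref{eq:kappa} and the inequality of arithmetic and geometric means give
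\begin{equation}\label{eq:windows}
|\hat\mu(ha^nb^{-m})|\le\prod_{s<w}\kappa^{\alpha_j(hb^{l_s}\theta)}\le\frac1w\sum_{s<w}\kappa^{w\alpha_j(hb^{l_s}\theta)}.
\end{equation}
Call $l\ge0$ \emph{separating} if $\|hb^l\theta\|\ge\delta$ for all $1\le h\le2H$. We will place our intervals at separating positions.

\begin{lem}\label{lem:count}
If $l$ is separating and $0<z\le1$, then
\[
\sum_{0<|h|\le H}z^{\alpha_j(hb^l\theta)}\le(1+(b+1)z)^j-1.
\]
\end{lem}

\begin{proof}
For $y\in\bR$, let $y_k\in[-\frac12,\frac12)$ be congruent to $b^ky$ modulo one, and put $d_k=by_k-y_{k+1}$. This is an integer with $|d_k|\le(b+1)/2$, so it takes at most $b+1$ nonzero values. It vanishes when $\|b^ky\|<\eta$. Thus the word $(d_0,\dots,d_{j-1})$ has at most $\alpha_j(y)$ nonzero letters.

Since $y_0=\sum_{k<j}d_kb^{-k-1}+b^{-j}y_j$, two points with the same word are at distance less than $b^{-j}\le\delta$ modulo one. The points $hb^l\theta$ with $|h|\le H$ therefore have distinct words, and the zero word belongs to $h=0$. Summing $z$ to the number of nonzero letters over all other words gives the bound.
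\end{proof}

\begin{lem}\label{lem:sep}
Let $n$ be large and $\Lambda=\lceil4C_0\log n\rceil$. For every integer $P$ with $j\le P\le\sqrt n$, there is a separating $l\in[P,(\Lambda-1)P]$.
\end{lem}

\begin{proof}
Suppose not, and let $P'=(\Lambda-1)P$. For each $l\in[P,P']$, choose integers $1\le h_l\le2H$ and $p_l$ with $|h_lb^l\theta-p_l|<\delta$. For $P\le l<P'$,
\[
|bp_lh_{l+1}-p_{l+1}h_l|<bh_{l+1}\delta+h_l\delta\le1,
\]
so $p_{l+1}/h_{l+1}=bp_l/h_l$. Consequently, with $h=h_P$ and $p=p_P$,
\[
|b^P\theta-p/h|=b^{P-P'}\,|b^{P'}\theta-p_{P'}/h_{P'}|<\delta\,b^{P-P'}.
\]
In particular $p/h\ge\frac12$, and
\[
\bigl|a^nb^{P-m_n}\,Dh/p-1\bigr|<b^{-(\Lambda-2)P}\le b^{-3C_0P\log n}.
\]
The positive integers $Dh$ and $p$ are at most $b^{j+P+2}\le b^{3P}$, and $3P\le n/C_0$. This contradicts Lemma~\ref{lem:Baker}.
\end{proof}

Let $w=\lfloor\log K/(2\log\Lambda)\rfloor$. Then $j\Lambda^w\le K$. For large $n$ we also have $w\ge\log K/(3\log\log n)$, so that $\kappa^w\le\Theta^{-3}$. For $0\le s<w$, Lemma~\ref{lem:sep} with $P=j\Lambda^s$ provides a separating $l_s$ with
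\[
[l_s,l_s+j)\subset[j\Lambda^s,j\Lambda^{s+1}).
\]
These intervals are disjoint and lie in $[0,K)$. By \eqref{eq:windows} and Lemma~\ref{lem:count} with $z=\kappa^w$,
\[
\sum_{0<|h|\le H}|\hat\mu(ha^nb^{-m})|\le\exp\bigl((b+1)j\Theta^{-3}\bigr)-1\le\exp(C\Theta^{-2})-1\le\Theta^{-1}
\]
for large $n$.\qed

\subsection{Proof of Theorem~\ref{thm:time}}
We first give Stewart's argument~\cite{Stewart} in a form that compares two real numbers. Put $C_1=C_0+3$.

\begin{lem}\label{lem:pair}
Let $z\ne0$ be real, and let $J\ge2$ and $1\le P\le J/C_1$ be integers. Then $z$ or $a^Jz$ has an active index whose depth lies in $[P,C_1P\log J]$.
\end{lem}

\begin{proof}
Suppose not. Write $z_1=z$ and $z_2=a^Jz$, and put
\[
y_k=|z_k|\,b^{P-\tp(z_k)}\in[\tfrac12,\tfrac12b^P),\qquad L=\lfloor C_1P\log J\rfloor-P\ge C_0P\log J.
\]
By \eqref{eq:run}, $\|y_k\|<\eta b^{-L}$. Hence $y_k=r_k(1+\xi_k)$ with integers $1\le r_k\le b^P$ and $|\xi_k|<b^{-L}/4$. As $y_2/y_1=a^Jb^v$ for an integer $v$,
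\[
|a^Jb^vr_1/r_2-1|=\Bigl|\frac{1+\xi_2}{1+\xi_1}-1\Bigr|<b^{-L},
\]
contrary to Lemma~\ref{lem:Baker}.
\end{proof}

Fix $\ve=1/k$ with an integer $k\ge4$. Let $Q$ be an integer which is sufficiently large in terms of $a$, $b$, $\mu$ and $\ve$, but not of~$t$. Define
\[
t_j=Dta^j,\qquad U=(\log Q)^{3/2},\qquad\cE=\{j\in[Q,2Q):\alpha(t_j)\le U\}.
\]
We claim that
\begin{equation}\label{eq:E}
\#\cE\le CQ^{3\ve}.
\end{equation}
For $j\in[Q,2Q)\setminus\cE$, \eqref{eq:kappa} gives $|\hat\mu(ta^j)|\le\kappa^U\le1/Q$. So the theorem follows from \eqref{eq:E} by summing over dyadic $Q\le N$ and renaming $\ve$.

To prove the claim, put
\[
\Lambda=\lceil2C_1\log Q\rceil,\qquad w=\Bigl\lfloor\frac{\ve\log Q}{4\log\Lambda}\Bigr\rfloor.
\]
Then $\Lambda^w\le Q^{\ve/4}$ and $w^2>4U$. For $J\le Q$, the depth supplied by Lemma~\ref{lem:pair} lies in $[P,\Lambda P/2]$.

Let $Q^\ve\le R\le Q^{1-\ve}$. Call $j\in\cE$ \emph{$R$-paired} if it has a partner $j'\in\cE$ with $Q^\ve\le j'-j\le R$. The next lemma says that one active index of a paired element forces many more nearby.

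\begin{lem}\label{lem:local}
Let $j$ be $R$-paired with partner $j'$, and let $i_0\ge1$ be active for $t_j$. Then the interval $I=[i_0-R,\,i_0+R\log^2Q]$ satisfies
\[
\#(\cA(t_j)\cap I)+\#(\cA(t_{j'})\cap I)\ge w.
\]
\end{lem}

\begin{proof}
Let $J=j'-j$ and $L=\lceil J\log_ba\rceil$. Let $i_*\ge i_0$ be the least active index of $t_j$ such that $i_*+1,\dots,i_*+L$ are all inactive. Each active index in $[i_0,i_*)$ is followed by another within $L$ steps, and there are at most $U$ of them. Hence $i_*\le i_0+UL$.

Put $i=i_*+L$ and $z=t_j-pb^i$, where $p$ is the integer nearest to $t_jb^{-i}$. By \eqref{eq:run},
\[
|z|\,b^{-i_*}=\|t_jb^{-i_*}\|=b\,\|t_jb^{-i_*-1}\|\in[\eta,\tfrac12).
\]
Thus $\tp(z)=i_*$, and $i_*\le\tp(a^Jz)\le i$ because $a^J\le b^L$. Both $t_j-z$ and $t_{j'}-a^Jz$ are integer multiples of $b^i$. It follows that
\[
\cA(z)\subset\cA(t_j)\qquad\text{and}\qquad\cA(a^Jz)\subset\cA(t_{j'}).
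\]

Apply Lemma~\ref{lem:pair} to $z$ and $J$ with $P=\Lambda^r$ for $0\le r<w$. This is allowed, since $P\le Q^{\ve/4}\le J/C_1$. The ranges of depth are disjoint, so $z$ and $a^Jz$ together have at least $w$ active indices in $[i_*-Q^{\ve/4},i]$. This interval lies in $I$, because $(U+1)L\le R\log^2Q$.
\end{proof}

\begin{lem}\label{lem:global}
Any two $R$-paired elements differ by less than $RQ^\ve$.
\end{lem}

\begin{proof}
Suppose that $j_1,j_2$ are $R$-paired and $J=j_2-j_1\ge RQ^\ve$. Let $P_0=\lceil RQ^{\ve/2}\rceil$. Apply Lemma~\ref{lem:pair} to $t_{j_1}$ and $J$ with $P=P_0\Lambda^r$ for $0\le r<w$. This is allowed, since $P_0\Lambda^w\le2RQ^{3\ve/4}\le J/C_1$. For one $j\in\{j_1,j_2\}$, we obtain at least $w/2$ active indices of $t_j$, at mutual distances at least $P_0$ and of depth at most $2Q^{1-\ve/4}$.

Since $|t_j|\ge a^Q$, we have $\tp(t_j)\ge Q\log_ba$, so all these indices exceed $R+1$. The intervals attached to them by Lemma~\ref{lem:local} therefore lie in $[1,\infty)$. They are disjoint, as their length is at most $2R\log^2Q<P_0$. If $j'$ is a partner of $j$, we conclude that
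\[
2U\ge\alpha(t_j)+\alpha(t_{j'})\ge w^2/2,
\]
which contradicts $w^2>4U$.
\end{proof}

Let $\Gamma(X)$ be the largest number of elements of $\cE$ in a half-open interval of length~$X$. Consider such an interval of length $RQ^{2\ve}$. By Lemma~\ref{lem:global}, it contains at most $\Gamma(RQ^\ve)$ elements that are $R$-paired. In any subinterval of length $R$, the unpaired elements lie within $Q^\ve$ of the smallest of them. Hence
\[
\Gamma(RQ^{2\ve})\le\Gamma(RQ^\ve)+(Q^{2\ve}+1)(Q^\ve+1).
\]
Use this with $R=Q^{l\ve}$ for $l=1,\dots,k-2$, starting from $\Gamma(Q^{2\ve})\le Q^{2\ve}+1$. The result is $\#\cE\le\Gamma(Q)\le4kQ^{3\ve}$. This is \eqref{eq:E}, and Theorem~\ref{thm:time} is proved.\qed

\end{document}
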